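# Poisson statistics and the localization transition of critical Erdős–Rényi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be the adjacency matrix of the Erdős–Rényi graph $\mathbb G(N,d/N)$ with $d\sim b\log N$. Above an energy $E>2$, the matrix $A/\sqrt d$ has $N^{\rho(E)+o(1)}$ eigenvalues, for an explicit exponent $\rho$. We prove that these eigenvalues are asymptotically Poisson whenever $\rho(E)<1/2$. This was previously known for fewer than $\sqrt{\log N}$ eigenvalues. In the same range, all but $N^{2\rho(E)-1/2+o(1)}$ of the eigenvectors are exponentially localized around one vertex, and this count is sharp. For $\rho(E)>1/2$ localization breaks down, and a typical eigenvector satisfies $\|\mathbf w\|_\infty^2=N^{1-2\rho(E)+o(1)}$. This confirms the threshold $1/4$ for localization of all eigenvectors predicted by Alt, Ducatez and Knowles, and the mobility edge and fractal exponent predicted by Tarzia.

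## 1. Introduction

### 1.1. Overview

Let $A$ be the adjacency matrix of $\mathbb G=\mathbb G(N,d/N)$, and put $H=A/\sqrt d$. We study the spectrum of $H$ to the right of the support $[-2,2]$ of the semicircle law, at the critical scale
$$
\frac{d}{\log N}\longrightarrow b\in(0,b_*),\qquad b_*=\frac1{\log 4-1}. \tag{1.1}
$$
This part of the spectrum is created by vertices of degree larger than $2d$ [1, 12]. There are $N^{\rho(E)+o(1)}$ eigenvalues above $E>2$, with $\rho$ given in (1.2), and each eigenvector is concentrated near the vertices whose degree matches its energy [2]. The question is whether these vertices act independently or hybridize.

Alt, Ducatez and Knowles [3] proved Poisson statistics for the top $d^{1/2-\varepsilon}$ eigenvalues and localization for the top $d^{1/4-\varepsilon}$ eigenvectors. With smaller windows, their results extend down to $d\ge(\log\log N)^{4+\varepsilon}$. Hiesmayr and McKenzie [8] treated the spectral edge of still sparser graphs, including constant $d$. In [4], localization was proved for $\rho<1/24$, and the optimal condition for all eigenvectors to be localized was predicted to be $\rho<1/4$.

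Tarzia [11] predicted, on heuristic and numerical grounds, a mobility edge at $\rho=1/2$. In his picture the eigenvalues are Poisson for $\rho<1/2$, while for $\rho>1/2$ an eigenvector spreads over $N^{2\rho-1}$ centres. Such a fractal phase is known rigorously for the Rosenzweig–Porter model [10]. Quantum dynamics on $\mathbb G$ is the subject of the recent preprint [5], whose text was not available to us.

We prove the following phase diagram.

| Energy | Eigenvalues | Eigenvectors |
|---|---|---|
| $\rho<1/4$ | Poisson | each is localized at one vertex |
| $1/4<\rho<1/2$ | Poisson | localized at one vertex, with $N^{2\rho-1/2+o(1)}$ exceptions |
| $\rho>1/2$ | not treated | typically $\lVert\mathbf w\rVert_\infty^2=N^{1-2\rho+o(1)}$ |

We do not treat $d\ll\log N$. For $\rho>1/2$, we neither identify the local eigenvalue statistics nor exclude a vanishing fraction of exceptional eigenvectors.

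*Conventions.* We always assume (1.1) and take $N$ large. The positive constants $C,c$ may depend on all fixed parameters. A statement holds *with high probability* if its probability tends to one. It holds *with very high probability* if, for every fixed $\nu$, it holds with probability at least $1-N^{-\nu}$, with constants that may depend on $\nu$.

### 1.2. Results

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$, and let $(\mathbf w_j)$ be any orthonormal eigenbasis. We discard the outlier $\lambda_1\approx\sqrt d$ and set $\Phi=\sum_{j\ge2}\delta_{\lambda_j}$. For $\lambda>2$ define
$$
m=\frac{\lambda-\sqrt{\lambda^2-4}}2,\qquad \alpha=\frac\lambda m=1+\frac1{m^2},\qquad \rho(\lambda)=1-b(\alpha\log\alpha-\alpha+1). \tag{1.2}
$$
The function $\rho$ is strictly decreasing. Fix $E_1$ with $\rho(E_1)<0$. By [2, Theorem 1.7] and the degree distribution, with high probability
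$$
\lambda_2<E_1,\qquad \Phi([E,\infty))=N^{\rho(E)+o(1)}\quad\text{for fixed }E>2\text{ with }\rho(E)>0. \tag{1.3}
$$
With $g$ the standard Gaussian density, put
$$
\mathfrak n(\lambda)=\frac{2d(\alpha-1)^{5/2}}{\sqrt\alpha\,(\alpha-2)}\sum_{k\ge0}Ne^{-d}\frac{d^k}{k!}\;g\Big(\frac{\alpha-1}{\sqrt\alpha}(k-k_*)\Big),\qquad k_*=d\alpha-\frac{\alpha}{(\alpha-1)(\alpha-2)}.
$$
Then $\mathfrak n(\lambda)=N^{\rho(\lambda)+o(1)}$.

**Theorem 1.1 (Poisson statistics).** *Fix $E>2$ with $0<\rho(E)<1/2$. There are $c>0$ and a deterministic function $\hat{\mathfrak n}$, with $\hat{\mathfrak n}=(1+o(1))\mathfrak n$ uniformly on $[E,E_1]$, such that the following holds. If $\Psi$ is the Poisson process on $[E,E_1]$ with intensity $\hat{\mathfrak n}(\lambda)\,\mathrm d\lambda$, then for all $n$ and all $s_1,\dots,s_n\in[E,E_1]$,*
$$
d_{\rm TV}\Big(\big(\Phi([s_i,\infty))\big)_{i\le n},\ \big(\Psi([s_i,\infty))\big)_{i\le n}\Big)\le nN^{-c}.
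$$

Thus the window of [3] may contain $N^{1/2-\varepsilon}$ points instead of $d^{1/2-\varepsilon}$. The $s_i$ may depend on $N$, so the theorem also resolves single level spacings. In particular, for fixed $\lambda$ with $0<\rho(\lambda)<1/2$, the process $\sum_{j\ge2}\delta_{\mathfrak n(\lambda)(\lambda_j-\lambda)}$ converges to the Poisson process of intensity one. At the spectral edge, $\mathfrak n$ reduces after rescaling to the intensity found in [3].

**Theorem 1.2 (Localization).** *Fix $E>2$ with $0<\rho(E)<1/2$, and fix $\varepsilon>0$. There are $C,c>0$ such that, with high probability, the indices $j\ge2$ with $\lambda_j\ge E$ satisfy the following.*

*(i) For all but at most $N^{2\rho(E)-1/2+\varepsilon}$ of them, there is a vertex $x$ with $|w_j(x)|\ge c$ and*
$$
\|\mathbf w_j|_{B_r(x)^c}\|\le Ce^{-cr}+N^{-c}\qquad\text{for all } r\ge0,
$$
*where $B_r(x)$ is the ball of radius $r$ around $x$. In particular, there are no exceptions if $\rho(E)<1/4$ and $\varepsilon$ is small.*

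*(ii) If $\rho(E)>1/4$, then for at least $N^{2\rho(E)-1/2-\varepsilon}$ of them there are two vertices $x,y$ at distance at least $c\log N/\log d$ with $|w_j(x)|\ge c$ and $|w_j(y)|\ge c$.*

**Theorem 1.3 (Fractal phase).** *Fix $E>2$ with $\rho(E)\ge1/2$, and fix $\varepsilon>0$. There is $c>0$ such that, with high probability, all but a fraction $N^{-c}$ of the indices $j\ge2$ with $\lambda_j\ge E$ satisfy*
$$
N^{1-2\rho(E)-\varepsilon}\le\|\mathbf w_j\|_\infty^2\le N^{1-2\rho(E)+\varepsilon}.
$$

Such energies exist exactly when $b<b_*/2$. By (1.3), almost all eigenvalues above $E$ lie in any fixed neighbourhood of $E$. The two theorems therefore describe typical eigenvectors at energy $E$, and they place the transition at $\rho(E)=1/2$.

Section 2 collects standard facts and outlines the argument. Section 3 contains the main probabilistic estimates. The theorems are proved in Sections 4–6.

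## 2. Basic definitions and overview of proof

### 2.1. Basic definitions

We write $D_x$ for the degree of $x$, $\mathbf 1_x$ for the standard basis vector, and $\mathbf v|_X$ for the restriction of $\mathbf v$ to $X$, extended by zero. The matrix $H^{(X)}$ is $H$ with the rows and columns in $X$ set to zero. We let $G^{(X)}(z)$ be the inverse of $z-H^{(X)}$ on $\mathbb C^{X^c}$, and $G=G^{(\emptyset)}$. The trace norm is $\|\cdot\|_1$, and $\langle\xi\rangle=N^{-1}\sum_u\xi_u$.

Suppose that a function $F$ of the graph changes by at most $\ell$ when one edge is added. The Bernstein form of the bounded differences inequality [9, Section 3] gives
$$
\mathbb P\big(|F-\mathbb EF|>\ell\sqrt N\log^2N\big)\le Ce^{-c\log^3N}. \tag{2.1}
$$

Let $\tilde{\mathbb G}$ be the graph obtained by deleting the edges at a given vertex $x$; we mark its quantities by a tilde. It has the law of $\mathbb G$ conditioned on an event of probability $N^{-b+o(1)}$. It therefore inherits every property that holds with very high probability. Given $\tilde{\mathbb G}$ and $D_x$, the neighbours of $x$ can be coupled to $D_x$ independent uniform vertices, with failure probability $O(D_x^2/N)$.

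**Lemma 2.1.** *Fix $\tau\in(0,1/2]$, and call $u$ atypical if $|D_u-d|>\tau d$. There are $K,c>0$ such that, for each fixed $r$, the following hold with very high probability.*

1. *All degrees are at most $Kd$, and at most $N^{1-c}$ vertices are atypical.*
2. *Each ball of radius $r$ contains at most $K$ atypical vertices, and becomes a tree after deleting at most $K$ edges.*
3. *Each set of $s\le N/d^4$ vertices spans at most $3s/2+K$ edges.*
4. *$\pm(H-\mathbb EH)\le1+\tau+\operatorname{diag}(D_u/d)$ as quadratic forms.*

*Proof.* Part 1 follows from Bennett's inequality and (2.1).

If part 2 fails, there is a connected subgraph on $O(Kr)$ vertices which either is a tree containing $K+1$ atypical vertices, or has $K+1$ more edges than a tree. The numbers of edges leaving such a subgraph from its different vertices are independent. So the expected number of these subgraphs is at most $d^{O(Kr)}N^{1-cK}$, with $c$ depending only on $\tau$ and $b$.

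The expected number of sets of size $s$ violating part 3 is at most $(Cd^{3/2}\sqrt{s/N})^s(Csd/N)^K$, which we sum over $s$. Part 4 follows from part 1 and the Ihara–Bass bound [2, Proposition 3.13]; see also [1, Section 6]. ∎

In particular $\|H-\mathbb EH\|\le C$. Hence, for fixed $L$,
$$
\|H\mathbf v\|\le C\|\mathbf v\|\qquad\text{whenever }|\operatorname{supp}\mathbf v|\le LN/d. \tag{2.2}
$$

### 2.2. Overview of proof

Following [4], we remove about $N^\rho$ vertices of large degree, called hubs. The resolvent $R$ of the remaining graph is bounded. The neighbours of a hub are nearly uniform samples, so two hubs interact with strength $N^{-1/2+o(1)}$. The energy of a hub is determined by a sum of order $\log N$ samples from the diagonal of $R$.

The first main step is a local limit theorem for this sum, down to the scale $N^{-1/2+\varepsilon}$. Anticoncentration was obtained in [4] by a recursion based on Kesten's inequality. We instead use an induction on the frequency in the cavity equation. Two hubs then resonate with probability $N^{-1/2+o(1)}$. A given hub is unlikely to be in resonance if $\rho<1/2$, and no hub is in resonance if $\rho<1/4$.

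The second main step bounds the interaction from below. An expansion argument shows that every approximate eigenvector has mass $N^{-o(1)}$ outside any set of size $O(N/d)$. From this we deduce, up to factors $N^\varepsilon$, that an eigenvector satisfies $\|\mathbf w\|_\infty^2\le N\eta^2/n$ if there are $n\ge N^\varepsilon$ eigenvalues within $\eta$ of its own. Taking $\eta\approx N^{-\rho}$ gives the exponent $1-2\rho$.

## 3. The energy of a hub

Fix $E>2$ with $\rho(E)>0$ and a small $\varepsilon>0$. It suffices to prove the theorems with $\varepsilon$ replaced by a constant multiple. Choose $\kappa\in(0,1)$ so small that $E_0=E-2\kappa>2$ and $|\rho(E\pm2\kappa)-\rho(E)|\le\varepsilon$. Set
$$
I=[E,E_1],\qquad \mu=\rho(E_0),\qquad T=N^{1/2-\varepsilon},\qquad \delta=N^{-1/2+2\varepsilon}.
$$
Let $k_0=\lceil d\alpha(E_0)\rceil$. The set of *hubs* is $\mathcal V=\{x:D_x\ge k_0\}$, and we put $H_0=H^{(\mathcal V)}$. By Stirling's formula, $\mathbb P(D_x\ge k_0-l)=N^{\mu-1+o(1)}$ for fixed $l$. We take $K>\alpha(E_1)+1$ in Lemma 2.1.

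### 3.1. Spectral gap

The next lemma uses the strategy of [1].

**Lemma 3.1.** *With very high probability, the top eigenvalue of $H_0$ is at least $\sqrt d/2$, and all others have modulus at most $E_0+\kappa$. In that case, for $\lambda\in I$, the matrix $R=R(\lambda)=(\lambda-H_0)^{-1}$ has norm at most $1/\kappa$. Moreover, for each $r$ it is within $Ce^{-cr}$ of a polynomial in $H_0$ of degree $r$.*

*Proof.* Take $\tau=\kappa/8$, and let $U$ be the set of atypical vertices. Put $B=(H-\mathbb EH)^{(\mathcal V)}$. Up to $O(\sqrt d/N)$, the matrix $H_0-B$ is positive of rank one, with norm $(1-o(1))\sqrt d$. For the first claim it therefore suffices to show $\|B\|\le E_0+4\tau$.

Suppose that $\mathbf f$ is a unit eigenvector of $B$ whose eigenvalue has larger modulus. Lemma 2.1(4) gives $\|\mathbf f|_U\|^2\ge2\tau/K$. Hence, for fixed $r$,
$$
\frac{2\tau}K(E_0+4\tau)^{2r}\le\|(B^{2r})_{UU}\|\le\|(H_0^{2r})_{UU}\|+o(1)\le K\max_x(H_0^{2r})_{xx}+o(1). \tag{3.1}
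$$
The second inequality holds because the entries of $B^{2r}-H_0^{2r}$ are at most $d^{O(r)}/N$. The third holds because $(H_0^{2r})_{UU}$ is positive semidefinite with at most $K$ nonzero entries per row.

After deleting at most $2K$ edges, the ball $B_r(x)$ is a forest with at most one atypical vertex per tree. Root each tree at that vertex if there is one. Apply the Schur test with weights $(m_0/\sqrt d)^{\text{depth}}$, where $m_0=m(E_0)$. It bounds the norm of $H_0$ on this forest by
$$
\max\{\alpha(E_0)m_0,\ 1/m_0+(1+\tau)m_0\}\le E_0+\tau.
$$
Thus $(H_0^{2r})_{xx}\le(E_0+2\tau)^{2r}$. This contradicts (3.1) for large $r$, since $K$ does not depend on $r$.

For the last claim, let $\nu_0$ be the top eigenvalue of $H_0$ and use the polynomial
$$
y\mapsto\frac1{\lambda-y}\Big(1-\Big(\frac y\lambda\Big)^r\frac{\nu_0-y}{\nu_0-\lambda}\Big).\qquad∎
$$

### 3.2. The diagonal of the resolvent

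Write
$$
\xi_u=R_{uu},\qquad \chi(t)=\langle e^{it\xi}\rangle,\qquad \bar m=m+\frac{m^5}{d(1-m^2)}.
$$
Let $\zeta$ be an auxiliary random variable, independent of everything else, with a Schwartz density and a characteristic function supported in $[-1,1]$.

**Proposition 3.2.** *There is $c_1>0$ such that the following hold with very high probability, uniformly in $\lambda\in I$.*

*(i) The empirical law of $(\xi_u)$ has mean $\bar m+o(1/d)$, variance $(m^6+o(1))/d$, and fourth central moment $O(d^{-2})$.*

*(ii) For a deterministic function $\bar\chi$, we have $|\chi(t)-\bar\chi(t)|\le C|t|N^{-1/2}\log^2N$ for $|t|\le T$.*

*(iii) We have*
$$
|\chi(t)|\le\begin{cases}e^{-ct^2/d}&\text{if }|t|\le c_1\sqrt d,\\ 1-c&\text{if }c_1\sqrt d\le|t|\le d^{5/4},\\ o(1)&\text{if }d^{5/4}\le|t|\le T.\end{cases}
$$

*Proof.* Choose a smooth $f_0$ with $f_0(y)=1/y$ for $|y|\ge\kappa$, and put $f(y)=f_0(\lambda-y)$. By Lemma 3.1 we may redefine $\xi_u=f(H_0)_{uu}$, which is bounded for every graph.

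*Step 1: concentration.* Adding an edge changes $H_0$ by at most that edge and two stars with fewer than $k_0$ edges each. The change has trace norm $O(1)$. The Fourier transform of $f'$ is integrable, so Duhamel's formula shows that $f(H_0)$ also changes by $O(1)$ in trace norm. For $1$-Lipschitz $\phi$, the average $\langle\phi(\xi)\rangle$ therefore changes by $O(1/N)$. By (2.1), with very high probability,
$$
\langle\phi(\xi)\rangle=\mathbb E\phi(\xi_1)+O(N^{-1/2}\log^2N).
$$
A net in $(\lambda,t)$ gives (ii) with $\bar\chi=\mathbb E\chi$. It also reduces (i) to the corresponding statement for the law of $\xi_1$.

*Step 2: the cavity equation.* Delete the edges at vertex $1$ to obtain $\tilde{\mathbb G}$. Let $D$ be Poisson with mean $d$, and let $u_1,u_2,\dots$ be uniform vertices, independent of each other and of $\tilde{\mathbb G}$. We can couple so that, with probability $1-O(N^{-c})$, the neighbours of $1$ are $u_1,\dots,u_D$, the sets $\tilde{\mathcal V}$ and $\mathcal V$ agree, and Lemma 3.1 holds for both graphs.

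On this event Schur's formula gives $\xi_1=(\lambda-\Sigma)^{-1}$, where $\Sigma=d^{-1}\sum_{i,l\le D}\tilde R_{u_iu_l}$. Since $|\xi_1|\le1/\kappa$, this equals $f(\Sigma)$. Moreover, $N^{-2}\sum_{u,v}|\tilde R_{uv}|\le N^{-1/2}/\kappa$. Consequently,
$$
\mathbb E\phi(\xi_1)=\mathbb E\phi(f(Y))+O\big(\|\phi\|_\infty N^{-c}+\|\phi'\|_\infty dN^{-1/2}\big),\qquad Y=\frac1d\sum_{i\le D}\tilde\xi_{u_i}. \tag{3.2}
$$
In particular, $\bar\chi(t)=\mathbb Ee^{itf(Y)}+o(1)$ for $|t|\le T$.

*Step 3: moments.* Put $\bar\xi=\mathbb E\xi_1$. The matrix $H-H_0$ has rank $o(N)$, so the semicircle law gives $\bar\xi=m+o(1)$. Near $m$ we have $f(y)=1/(\lambda-y)$, because $\lambda-m=1/m>\kappa$.

Given $\tilde{\mathbb G}$, the $j$th cumulant of $Y$ is $d^{1-j}\langle\tilde\xi^j\rangle$. By Step 1, the first, second and fourth moments of $Y-\bar\xi$ are $O(N^{-1/3})$, $(\mathbb E\xi_1^2+o(1))/d$ and $O(d^{-2})$. Expand $f$ around $\bar\xi$ in (3.2). This first gives $\mathbb E(\xi_1-\bar\xi)^4=O(d^{-2})$, hence $\mathbb E\xi_1^2=m^2+o(1)$, and then
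$$
\operatorname{Var}\xi_1=\frac{m^6+o(1)}d,\qquad \bar\xi=\frac1{\lambda-\bar\xi}+\frac{m^5+o(1)}d.
$$
Subtracting $m=1/(\lambda-m)$ proves (i). The first bound of (iii) follows from (i) by Taylor expansion, for small $c_1$. By (ii), it suffices to prove the other two bounds for $\bar\chi$.

*Step 4: frequencies up to $d^{5/4}$.* For $|s|\le cd$ we have, with very high probability,
$$
\big|\mathbb E[e^{isY}\mid\tilde{\mathbb G}]\big|=\exp\big(-d\langle1-\cos(s\tilde\xi/d)\rangle\big)\le e^{-cs^2/d}.
$$
Linearizing $f$ at $\bar\xi$ gives $|\bar\chi(t)|\le e^{-ct^2/d}+Ct/d+o(1)$ for $0\le t\le cd$. This is at most $1-c$ on $[c_1\sqrt d,c_2d]$ if $c_2$ is small.

For $c_2d\le t\le d^{5/4}$, condition also on $D$, where we may assume $|D-d|\le d^{2/3}$. Now $Y$ has mean $m+o(1)$ and variance $O(d^{-2})$. Linearize $f$ at the conditional mean, and apply the first bound of (iii) to $\tilde\chi$ at a frequency of order $t/d$. This gives
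$$
|\bar\chi(t)|\le e^{-ct^2/d^2}+Ct/d^2+o(1).
$$
The second bound of (iii) follows, and so does $\bar\chi(d^{5/4})=o(1)$.

*Step 5: induction on the frequency.* Fix a small $\beta>0$. Suppose that there is a first $t_*\in[d^{5/4},T]$ with $|\bar\chi(t_*)|=\beta$. Condition on $\tilde{\mathbb G}$ and $D$ as before. By (ii), we may assume $|\tilde\chi|\le2\beta$ on $[d^{5/4},t_*]$. The density $q$ of $X=dY+\zeta/t_*$ then satisfies
$$
\|q\|_\infty+\|q'\|_\infty\le\int_{|t|\le t_*}(1+|t|)|\tilde\chi(t)|^D\,\mathrm dt\le C+d^3(1-c)^D+N(2\beta)^D\le C.
$$
Here we used that $D\asymp\log N$ and that $\beta$ is small.

The variable $X$ has bounded variance. So with probability $1-o(1)$ it lies in the interval $J$ of length $d^{1/8}$ centred at its mean. On $J$, the phase $t_*f(y/d)$ has a monotone derivative of size at least $ct_*/d\ge cd^{1/4}$. Integration by parts gives
$$
\int_Je^{it_*f(y/d)}q(y)\,\mathrm dy=O(d^{-1/8}).
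$$
Finally, $t_*|f(Y)-f(X/d)|\le C|\zeta|/d$. Hence $\bar\chi(t_*)=o(1)$, a contradiction. As $\beta$ was arbitrary, (iii) follows. ∎

We call $H_0$ *regular* if it satisfies the conclusions of Lemma 3.1 and Proposition 3.2.

### 3.3. Local limit theorem and Wegner estimate

For the rest of this section, fix a regular $H_0$ and $\lambda\in I$. Let $k\asymp d$, and let $u_1,\dots,u_k$ be independent uniform vertices. Put
$$
\mathbf h=\frac1{\sqrt d}\sum_i\mathbf 1_{u_i},\qquad a(\lambda)=\lambda-\langle\mathbf h,R(\lambda)\mathbf h\rangle,\qquad S_k=\sum_i\xi_{u_i}.
$$
Then $a'\ge1$, and
$$
d\,a(\lambda)=d\lambda-S_k-\sum_{i\ne l}R_{u_iu_l}. \tag{3.3}
$$
Let $q_k$ be the density of $S_k+\zeta/T$, and let $q_0$ be that of $\zeta/T$.

**Lemma 3.3.** *Let $\sigma_k^2=km^6/d$. Uniformly in $y$, and for each fixed $L$,*
$$
q_k(y)=\frac1{\sigma_k}g\Big(\frac{y-k\bar m}{\sigma_k}\Big)+o(1),\qquad q_k(y)\le C_Le^{-L|y-k\bar m|}+N^{-L}. \tag{3.4}
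$$
*Moreover, for all $s\geq 0$,*
$$
\mathbb P(|S_k-y|\le s)\le C(s+1/T),\qquad \mathbb P(|S_k-y|\le\delta)\ge c\delta\ \text{ if }y=k\bar m+O(1). \tag{3.5}
$$

*Proof.* By Proposition 3.2(iii), $|\chi(t)|^k$ is at most $e^{-ct^2}$ for $|t|\le c_1\sqrt d$, and its integral over $c_1\sqrt d\le|t|\le T$ is $o(1)$. By (i), $e^{-itk\bar m}\chi(t)^k=e^{-\sigma_k^2t^2/2}+o(1)$ for bounded $t$. Fourier inversion gives the first claim of (3.4). This implies (3.5), because $\zeta$ has rapidly decaying tails and $T\delta=N^\varepsilon$.

For the second claim of (3.4), split $S_k$ into two halves. The summands are bounded and have variance $O(1/d)$, so each centred half has bounded exponential moments of every fixed order. Put $v=|y-\mathbb ES_k|$; we may assume $v\ge3$. In $q_k(y)=\mathbb Eq_0(y-S_k)$, either one centred half has modulus at least $v/3$, or $|y-S_k|\ge1$. In the first case, integrate over the other half using the bound on its smoothed density. In the second case $q_0(y-S_k)\le N^{-L}$. ∎

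**Lemma 3.4 (Wegner estimate).** *Condition on arbitrary values of at most two of the $u_i$. Then $\mathbb P(|a(\lambda)|\le s)\le Cds$ for all $s\ge\delta$. Consequently,*
$$
\mathbb E\frac1{|a(\lambda)|\vee\delta}\le N^{o(1)}. \tag{3.6}
$$

*Proof.* Join two indices $i\ne l$ if $|R_{u_iu_l}|>1/T$. Each row of $R$ has bounded norm, so for any value of $u_i$ this has probability at most $CN^{-2\varepsilon}$. Split the unconditioned indices into $2Q$ blocks of comparable size, where $Q$ is fixed. Call a block *free* if all its indices are isolated.

Suppose that no block is free, and identify the conditioned indices with each other. The resulting graph has at least $2Q$ non-isolated vertices, so it contains a forest with $Q$ edges. Integrating out leaves one at a time bounds the probability of this by $(Ck^2N^{-2\varepsilon})^Q$. For large $Q$ this is at most $1/N$.

If a block $B$ is free, then by (3.3), $d\,a(\lambda)$ equals $-\sum_{i\in B}\xi_{u_i}$ plus a function of the samples outside $B$, up to an error $k^2/T$. Now apply (3.5) to the sum over $B$, and add over the blocks. ∎

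### 3.4. The intensity

Define $F_k(\lambda)=\mathbb P(S_k+\zeta/T>d\lambda)$, where $S_k$ also depends on $\lambda$. For each $N$, choose one regular matrix once and for all, and denote its functions by $F_k^\circ$. With $p_k=\mathbb P(\mathrm{Bin}(N-1,d/N)=k)$, set
$$
\hat{\mathfrak n}(\lambda)=-\sum_{k_0\le k\le Kd}Np_k\,(F_k^\circ)'(\lambda).
$$

**Lemma 3.5.** *The functions $F_k^\circ$ are nonincreasing on $I$, and for every regular $H_0$,*
$$
\mathbb P(a(\lambda)<0)=F_k^\circ(\lambda)+O(\delta). \tag{3.7}
$$
*Moreover, $\hat{\mathfrak n}=(1+o(1))\mathfrak n$ uniformly on $I$, and $\sum_{k_0\le k\le Kd}Np_kF_k^\circ(E_1)\le N^{-c}$.*

*Proof.* By (3.3), the events $\{a(\lambda)<0\}$ and $\{S_k+\zeta/T>d\lambda\}$ can differ only if $|S_k-d\lambda|$ is at most $|\zeta|/T$, or at most $k^2|R_{u_iu_l}|$ for some $i\ne l$. Condition on $\zeta$, respectively on $(u_i,u_l)$, and use (3.5). Since $\mathbb E|R_{u_1u_2}|\le CN^{-1/2}$, the total probability is $O(\delta)$. Fourier inversion and Proposition 3.2(ii), (iii) give
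$$
|F_k-F_k^\circ|\le\int_{|t|\le T}\big|\chi(t)^k-\chi^\circ(t)^k\big|\frac{\mathrm dt}{|t|}\le N^{-1/2+o(1)}.
$$
This proves (3.7).

Next, $\partial_\lambda\xi_u=-(R^2)_{uu}\in[-C,0]$, so
$$
-F_k'(\lambda)=\mathbb E\Big[\Big(d-\sum_i\partial_\lambda\xi_{u_i}\Big)q_0(d\lambda-S_k)\Big]\in\big[0,\,Cd\,q_k(d\lambda)\big]. \tag{3.8}
$$
We have $\langle|\xi-m|\rangle=O(d^{-1/2})$ on $I$ and $|\partial_\lambda^2\xi_u|\le C$. Difference quotients with step $d^{-1/4}$ therefore give $\langle|\partial_\lambda\xi-m'|\rangle=o(1)$, where $m'=-m^2/(1-m^2)$. Since $q_{k-1}$ is bounded, replacing each $\partial_\lambda\xi_{u_i}$ by $m'$ in (3.8) costs $o(d)$. For $k=k_*+O(1)$ we have $d\lambda-k\bar m=m(k_*-k)+o(1)$, and hence
$$
-F_k'(\lambda)=\frac{2d}{(1-m^2)\sqrt\alpha\,m^3}\;g\Big(\frac{k-k_*}{\sqrt\alpha\,m^2}\Big)+o(d). \tag{3.9}
$$
As $m^{-2}=\alpha-1$, these are the terms of $\mathfrak n$. The terms with large $|k-k_*|$ are negligible by (3.8) and (3.4), because $p_k\le(2K)^{|k-k_*|+1}p_{\lfloor k_*\rfloor}$ and $L$ is arbitrary.

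Finally, take $c>0$ small. For $k\le(\alpha(E_1)-c)d$, the exponential moment bound gives $F_k^\circ(E_1)\le N^{-2}$. The larger $k$ have $\sum_k Np_k\le N^{-c}$, because $\rho(E_1)<0$. ∎

## 4. The localized phase – proofs of Theorems 1.1 and 1.2(i)

In this section $\rho(E)<1/2$, and $\varepsilon$ is so small that $\mu+16\varepsilon<1/2$. Let $\mathcal F$ be the $\sigma$-algebra generated by $\mathcal V$, $(D_x)_{x\in\mathcal V}$ and $H_0$.

### 4.1. Decoupling of the hubs

Let $\mathcal V^+$ consist of $\mathcal V$ and the vertices of degree $k_0-1$ in the graph of $H_0$. With probability $1-O(N^{-c})$, the matrix $H_0$ is regular, the hubs have degree at most $Kd$, and $|\mathcal V^+|\le N^{\mu+\varepsilon}$. We work on this $\mathcal F$-measurable event.

**Lemma 4.1.** *There are random vertices $(u_{x,i}:x\in\mathcal V,\ i\le D_x)$, independent and uniform given $\mathcal F$, such that with probability $1-O(N^{-c})$ the following hold. The neighbours of each hub $x$ are $u_{x,1},\dots,u_{x,D_x}$, and distinct hubs are at distance at least $c\log N/\log d$.*

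*Proof.* The expected number of paths of length at most $r$ between two hubs is at most $d^rN^{2\mu-1+o(1)}$. This proves the claim on distances.

Condition on $\mathcal F$ and on the hubs being at mutual distance at least three. All compatible graphs have the same number of edges. So the neighbourhoods of the hubs are uniform among disjoint subsets of $(\mathcal V^+)^c$ with the prescribed sizes. Independent samples are distinct and avoid $\mathcal V^+$ with probability $1-O(d^2|\mathcal V^+|^2/N)$, and conditioned on this they have the same law. ∎

From now on, probabilities are computed for the independent samples, given $\mathcal F$. Conclusions about $H$ are drawn on the event of Lemma 4.1. Define $\mathbf h_x$ and $a_x(\lambda)$ from the samples of $x$ as in Section 3.3, and put
$$
M_{xy}=\langle\mathbf h_x,R(\lambda)\mathbf h_y\rangle,\qquad \mathbf v_x=\mathbf 1_x+R(\lambda)\mathbf h_x.
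$$
Let $\theta_x$ be the zero of $a_x$ in $I$, if there is one. At $\lambda=\theta_x$, the vector $\mathbf v_x$ is, up to normalization, the global approximate eigenvector of [4]. On the event of Lemma 4.1, the vectors $\mathbf h_x=H\mathbf 1_x$ are orthogonal and have bounded norm. Thus $1\le a_x'\le C$, and Lemma 3.1 gives
$$
1\le\|\mathbf v_x\|\le C,\qquad \|\mathbf v_x|_{B_r(x)^c}\|\le Ce^{-cr}. \tag{4.1}
$$

Set $\Delta=N^{-1/2+6\varepsilon}$ and $\omega=N^{\mu-1/2+8\varepsilon}$. Let $X\subset\mathcal V$ have at most two elements, and put $W=\mathcal V\setminus X$. We call $(X,\lambda)$ *nonresonant* if, at $\lambda$,
$$
\min_{y\in W}|a_y|\ge\Delta,\qquad \sum_{\substack{y,y'\in W\\ y\ne y'}}\frac{M_{yy'}^2}{|a_y||a_{y'}|}\le\frac14,\qquad \sum_{x\in X}\sum_{y\in W}\frac{M_{xy}^2}{|a_y|}\le N^{-1/2}. \tag{4.2}
$$

**Lemma 4.2.** *Condition on $\mathcal F$ and on the samples of the hubs in $X$, and let $\lambda\in I$ be determined by them. Then $(X,\lambda)$ is nonresonant with probability at least $1-\omega$.*

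*Proof.* By Lemma 3.4, the first condition fails with probability at most $Cd\Delta|\mathcal V|$. For $x\ne y$ we have $M_{xy}^2\le K\sum_i(R\mathbf h_x)_{u_{y,i}}^2$. In the $i$th term, condition on $u_{y,i}$ and use (3.6). Since $\|R\mathbf h_x\|\le N^{o(1)}$, we get
$$
\mathbb E\Big[\frac{M_{xy}^2}{|a_y|\vee\delta}\,\Big|\,\mathbf h_x\Big]\le N^{-1+o(1)}.
$$
Use (3.6) once more for the first sum in (4.2). With denominators truncated at $\delta$, the two sums then have expectations at most $|\mathcal V|^2N^{-1+o(1)}$ and $|\mathcal V|N^{-1+o(1)}$. Markov's inequality finishes the proof. ∎

**Lemma 4.3.** *If $(X,\lambda)$ is nonresonant, then $\|G^{(X)}(\lambda)\|\le C/\Delta$, and for $x,x'\in X$,*
$$
\|G^{(X)}\mathbf h_x-R\mathbf h_x\|\le CN^{-3\varepsilon},\qquad \langle\mathbf h_{x'},G^{(X)}\mathbf h_x\rangle=M_{x'x}+O(N^{-1/2}). \tag{4.3}
$$
*If $(\emptyset,\lambda)$ is nonresonant, then $\Phi([\lambda,\infty))=|\{x\in\mathcal V:a_x(\lambda)<0\}|$.*

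*Proof.* With $a=\operatorname{diag}(a_y)_{y\in W}$, write
$$
\lambda-M_{WW}=|a|^{1/2}(\operatorname{sgn}a-B)|a|^{1/2}.
$$
By (4.2), $\|B\|\le1/2$. Let $V$ be the matrix with columns $(\mathbf v_y)_{y\in W}$, so that $\|V\|\le C$. Schur's formula gives
$$
G^{(X)}=G^{(\mathcal V)}+V|a|^{-1/2}(\operatorname{sgn}a-B)^{-1}|a|^{-1/2}V^*.
$$
Since $(V^*\mathbf h_x)_y=M_{xy}$, we have $\||a|^{-1/2}V^*\mathbf h_x\|\le N^{-1/4}$. The three estimates follow.

For $X=\emptyset$, the number of negative eigenvalues of $\lambda-H$ is the sum of those of $\lambda-H_0$ and of the Schur complement $\lambda-M$. The former has exactly one, and the latter has as many as $a$. ∎

### 4.2. Proof of Theorem 1.1

By Lemmas 4.1–4.3, with probability $1-O(nN^{-c})$,
$$
\Phi([s_i,\infty))=\sum_{x\in\mathcal V}\mathbb 1_{a_x(s_i)<0}\qquad\text{for all }i\le n.
$$
Give each hub an independent mark $\vartheta_x$ with $\mathbb P(\vartheta_x>s)=F^\circ_{D_x}(s)$ for $s\in I$. The indicators $\mathbb 1_{a_x(s_i)<0}$ are monotone in $s_i$, so their joint law is determined by their means. By (3.7), it is within $O(n\delta)$ in total variation of the law of $(\mathbb 1_{\vartheta_x>s_i})_i$. Making this replacement at all hubs costs $O(n\delta|\mathcal V|)=O(nN^{-c})$.

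It remains to approximate the degree counts. We use the Chen–Stein bound [6, Theorem 10.B]. Let $(I_i)$ be indicators with means $\pi_i$, and for each $i$ let $(J_{li})_l$ be coupled to them with the law of $(I_l)_l$ given $I_i=1$. Then $(I_i)$ is within total variation distance
$$
C\sum_i\pi_i\Big(\pi_i+\sum_{l\ne i}\mathbb E|I_l-J_{li}|\Big)
$$
of independent Poisson variables with the same means.

Apply this to the indicators of $\{D_x=k\}$ for $k_0\le k\le Kd$, coupling by resampling the edges at $x$. An indicator at $y\ne x$ changes only if the edge $xy$ changes and $y$ has at least $k_0-1$ other neighbours. This has probability $N^{\mu-2+o(1)}$, so the bound is $N^{2\mu-1+o(1)}$.

We may therefore take the numbers of hubs of each degree $k$ to be independent Poisson variables with means $Np_k$. The marks in $I$ then form a Poisson process of intensity $\hat{\mathfrak n}$. By Lemma 3.5, there is no mark above $E_1$ with probability $1-N^{-c}$. ∎

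### 4.3. Proof of Theorem 1.2(i)

With high probability, $(\emptyset,E)$ and $(\emptyset,E_1)$ are nonresonant and $\lambda_2<E_1$. Then $\Phi([E,\infty))$ is the number of hubs for which $\theta_x$ exists, and each such hub has $\theta_x\ge E+c\Delta$. Call such a hub *good* if $(\{x\},\theta_x)$ is nonresonant. By Lemma 4.2 and Markov's inequality, with high probability the number that are not good is at most
$$
N^{\mu+2\varepsilon}\omega\le N^{2\rho(E)-1/2+12\varepsilon}.
$$

Let $x$ be good, and put $\boldsymbol\psi=\mathbf 1_x+G^{(\{x\})}(\theta_x)\mathbf h_x$. By (4.3), $\|(H-\theta_x)\boldsymbol\psi\|\le CN^{-1/2}$, so $H$ has an eigenvalue $\lambda_j=\theta_x+O(N^{-1/2})$. The minor $H^{(\{x\})}$ has no eigenvalue within $c\Delta$ of $\theta_x$. By interlacing, $\lambda_j$ is the only eigenvalue of $H$ in that interval. Hence, by (4.3) again,
$$
\mathbf w_j=\pm\frac{\mathbf v_x(\theta_x)}{\|\mathbf v_x(\theta_x)\|}+O(N^{-3\varepsilon}),
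$$
and (4.1) gives the claimed estimates.

By (4.2), the energies $\theta_x$ of good hubs are $c\Delta$-separated. Distinct good hubs therefore give distinct indices $j\ge2$ with $\lambda_j\ge E$. ∎

## 5. Resonant pairs – proof of Theorem 1.2(ii)

### 5.1. There are no sparse approximate eigenvectors

The next proposition holds under (1.1) alone. It adapts the unique-neighbour method for sparse vectors of Basak and Rudelson [7] (see [13] for symmetric matrices) to graphs that contain vertices of small degree.

**Proposition 5.1.** *Fix $L\geq 1$, and let $\mathcal R=\{y:D_y<2d\}$. With very high probability, for all $\lambda\in[1,2E_1]$ and all $\mathbf v$ with $|\operatorname{supp}\mathbf v|\le LN/d$,*
$$
\big\|((H-\lambda)\mathbf v)|_{\mathcal R}\big\|\ge N^{-C/\log d}\,\|\mathbf v\|.
$$

*Proof.* We use Lemma 2.1 with $\tau=1/2$. Let $\mathcal L=\{u:D_u<d/2\}$. For $u\in U$, a *private neighbour* of $u$ is a vertex outside $U$ whose only neighbour in $U$ is $u$. Let $B(U)$ be the set of $u\in U\setminus\mathcal L$ with fewer than $e^{-L}d/4$ private neighbours. We claim that, with very high probability,
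$$
|B(U)|\le|U|/\sqrt d\qquad\text{whenever }|U|\le LN/d. \tag{5.1}
$$

First let $1\le|U|\le N/d^6$. Let $U_2$ be the set of vertices outside $U$ with at least two neighbours in $U$. Let $\ell$ be the number of edges from $U$ to $U\cup U_2$, so that $|U_2|\le \ell/2$. Lemma 2.1(3) applied to $U\cup U_2$ gives $\ell\le6|U|+4K$. Each vertex of $B(U)$ meets at least $d/4$ of these edges, which gives (5.1).

Now let $s=|U|\ge N/d^6$, and fix $B\subset U$ with $|B|\ge s/\sqrt d$. The total number of private neighbours of $B$ is binomial with mean at least $e^{-L}d|B|/2$. It is below $e^{-L}d|B|/4$ with probability at most $e^{-cs\sqrt d}$. There are at most $(2ed^6)^s$ pairs $(U,B)$, so (5.1) follows by a union bound.

Put $\mathbf r=((H-\lambda)\mathbf v)|_{\mathcal R}$. Given $U$ with $|U|\le LN/d$, let $U'$ be the union of $B(U)$ and the connected components of $\mathcal L$ adjacent to it. By Lemma 2.1(2), $|U'|\le(K+1)|U|/\sqrt d$. We show that
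$$
\|\mathbf v|_{(U')^c}\|\le C\big(\|\mathbf v|_{U^c}\|+\|\mathbf r\|\big). \tag{5.2}
$$

At a private neighbour $y\in\mathcal R$ of $u$, we have
$$
r_y=\frac{v_u}{\sqrt d}+\big((H-\lambda)(\mathbf v|_{U^c})\big)_y.
$$
Let $Y=(\mathcal L\cup B(U))^c$. Each $u\in U\cap Y$ has at least $cd$ such neighbours, since at most $K$ of its neighbours lie outside $\mathcal R$. Summing squares and using (2.2) bounds $\|\mathbf v|_Y\|$ by the right-hand side of (5.2).

The rest of $(U')^c$ is $\mathcal L'=\mathcal L\setminus U'$, and all its neighbours lie in $\mathcal L'\cup Y$. The restriction of $H$ to $\mathcal L'$ has norm at most $K/\sqrt d$. The equations at the vertices of $\mathcal L'$ therefore give
$$
(\lambda-K/\sqrt d)\|\mathbf v|_{\mathcal L'}\|\le\|\mathbf r\|+C\|\mathbf v|_Y\|.
$$
This proves (5.2).

Iterate (5.2), starting from $U=\operatorname{supp}\mathbf v$. After $O(\log N/\log d)$ steps the set is empty, and the claim follows. ∎

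### 5.2. Proof of Theorem 1.2(ii)

We keep the setting of Section 4, with $\varepsilon$ so small that $2\rho(E)-1/2>9\varepsilon$. Let $E'=E+\kappa$, $k=\lceil d\alpha(E')\rceil$ and $J=[E',E'+1/d]$. By the Poisson approximation in Section 4.2, with high probability there are $n_k=N^{\rho(E')+o(1)}$ hubs of degree $k$. Split them into two halves $V_1,V_2$ in an $\mathcal F$-measurable way.

*Step 1: large tails.* For a hub $x$ with $\theta_x\in J$, take $\mathbf v_x=\mathbf v_x(\theta_x)$ and set
$$
U_x=\big\{u:\ N^{-1/2+4\varepsilon}\le|v_x(u)|\le N^{-1/2+5\varepsilon}\big\}.
$$
We claim that, with high probability, all these hubs satisfy
$$
|U_x|\ge N^{1-8\varepsilon-o(1)}. \tag{5.3}
$$
Let $U=\{u:|v_x(u)|\ge N^{-1/2+4\varepsilon}\}$. This set contains $x$ and has at most $CN^{1-8\varepsilon}$ elements. The vector $(H-\theta_x)\mathbf v_x$ vanishes off $\mathcal V$, and hence on $\mathcal R$. On $\mathcal R$, the vector $(H-\theta_x)(\mathbf v_x|_U)$ therefore has entries $O(\sqrt d\,N^{-1/2+4\varepsilon})$, and at most $Cd|U|$ of them are nonzero. Proposition 5.1 gives $|U|\ge N^{1-8\varepsilon-o(1)}$. Since $|U\setminus U_x|\le CN^{1-10\varepsilon}$, (5.3) follows.

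By (3.7) and (3.9), each $x\in V_1$ has $\theta_x\in J$ with probability at least $c$, independently. By Lemma 4.2, all but $o(n_k)$ of these hubs are good. So with high probability there is a set $V_1'\subset V_1$ of at least $cn_k$ hubs which satisfy (5.3) and have $c\Delta$-separated energies in $J$. We choose it as a function of $\mathcal F$ and the samples of $V_1$.

*Step 2: many resonances.* Call $(x,y)\in V_1\times V_2$ a *match* if $\theta_x\in J$ and
$$
|a_y(\theta_x)|\le\delta,\qquad N^{-1/2+3\varepsilon}\le|M_{xy}(\theta_x)|\le N^{-1/2+5\varepsilon}.
$$
Condition on the samples of $V_1$. Fix $x\in V_1'$ and $y\in V_2$, and take $\lambda=\theta_x$ and $u_i=u_{y,i}$. By (5.3) and (3.5), the event
$$
u_1\in U_x,\qquad |S_k-d\theta_x|\le\delta
$$
has probability at least $\delta N^{-8\varepsilon-o(1)}$. It produces a match unless $|R_{u_iu_l}|>1/T$ for some $i\ne l$, or $|(R\mathbf h_x)_{u_i}|>1/T$ for some $i\ge2$.

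Given $u_1$, each of these exceptions involves at most two further samples and has probability at most $N^{-2\varepsilon+o(1)}$. Conditioning on those samples and using (3.5) shows that the exceptions remove only a fraction $o(1)$ of the event.

By separation, each $y$ matches at most one $x\in V_1'$. Different $y$ are independent. With high probability there are thus at least $n_k^2\delta N^{-8\varepsilon-o(1)}$ matches. By Lemmas 3.4 and 4.2, the expected number of matches for which $(\{x,y\},\theta_x)$ is resonant is at most $Cn_k^2d\delta\omega$. This is polynomially smaller, because $\mu+16\varepsilon<1/2$. Hence at least $N^{2\rho(E)-1/2-9\varepsilon}$ nonresonant matches remain.

*Step 3: hybridization.* Take a nonresonant match, and write $X=\{x,y\}$, $\theta=\theta_x$ and $t=M_{xy}(\theta)$. Note that $\delta\ll|t|\ll\Delta$. Put $\boldsymbol\psi_x=\mathbf 1_x+G^{(X)}(\theta)\mathbf h_x$, and define $\boldsymbol\psi_y$ likewise. By (4.3),
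$$
(H-\theta)\boldsymbol\psi_x=t\mathbf 1_y+O(\delta),\qquad (H-\theta)\boldsymbol\psi_y=t\mathbf 1_x+O(\delta). \tag{5.4}
$$
By (4.1), (4.3) and the distance between hubs, these vectors have bounded norm and $\langle\boldsymbol\psi_x,\boldsymbol\psi_y\rangle=o(1)$.

By (5.4), there is an index $j$ with $|\lambda_j-\theta|\le2|t|$. The vector $\mathbf w_j-w_j(x)\boldsymbol\psi_x-w_j(y)\boldsymbol\psi_y$ equals $(\theta-\lambda_j)G^{(X)}(\mathbf w_j|_{X^c})$, which has norm $O(|t|/\Delta)=o(1)$. Hence $|w_j(x)|+|w_j(y)|\ge c$.

Testing (5.4) against $\mathbf w_j$ gives
$$
|w_j(y)|\le2|\langle\mathbf w_j,\boldsymbol\psi_x\rangle|+o(1)\le C|w_j(x)|+o(1),
$$
and the same with $x$ and $y$ exchanged. So both coordinates have modulus at least $c$. At all other hubs $\mathbf w_j$ is $o(1)$, so distinct matches give distinct indices $j$. ∎

## 6. The fractal phase – proof of Theorem 1.3

Throughout this section $\rho=\rho(E)\ge1/2$, and $\varepsilon$ is small depending on $E$.

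### 6.1. Eigenvectors with nearby eigenvalues

Consider parameters
$$
z=\lambda+i\eta,\qquad \lambda\in I,\qquad N^{-1}\le\eta\le N^{-\varepsilon},\qquad N^{10\varepsilon}\le n\le N,\qquad \Theta=\frac n{N\eta^2}. \tag{6.1}
$$
Constant factors in these ranges will play no role. Let $P$ be the spectral projection of $H$ onto $[\lambda-\eta,\lambda+\eta]$, and let $\mathcal N(\lambda,\eta)$ be its rank. Since $\|G\|\le1/\eta$, the orthogonal projection $\Pi_V$ onto any subspace $V$ satisfies
$$
\frac1N\sum_u\|\Pi_VG\mathbf 1_u\|^2\le\frac{\dim V}{N\eta^2}\le N^{-10\varepsilon}\,\Theta\dim V. \tag{6.2}
$$
The same holds for minors. Deleting a deterministic set of $O(\log N)$ vertices leaves an Erdős–Rényi graph that satisfies (1.1), so the results below and Proposition 5.1 also apply to it.

**Lemma 6.1.** *Fix $\beta>0$, and take deterministic parameters as in (6.1). The following holds with very high probability. If $\mathcal N(\lambda,\eta)\ge n$ and $\|G(z)\|_1\le N^{1+\varepsilon/2}$, then $\|G(z)\mathbf 1_u\|^2\ge N^{-7\varepsilon}\Theta$ for all but at most $\beta N$ vertices $u$.*

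*Proof.* Let $\Xi$ be the event in the hypothesis, and let $Z$ be the set of vertices violating the bound. Put $p=\lceil\log N\rceil$ and $X=\{1,\dots,p\}$. By exchangeability,
$$
(\beta/2)^p\,\mathbb P(\Xi,\ |Z|>\beta N)\le\mathbb P(\Xi,\ X\subset Z).
$$
It therefore suffices to bound the right-hand side by $N^{-\nu}$ for each fixed $\nu$. Condition on $H^{(X)}$. By interlacing, we may assume that it has at least $n/2$ eigenvalues in the window and that $\|G^{(X)}\|_1\le2N^{1+\varepsilon/2}$.

*Step 1: some columns are large.* Fix a large $L$. Let $\mathbf v$ be a unit eigenvector of $H^{(X)}$ with eigenvalue in the window, and let $|U|\le LN/d$. Proposition 5.1 gives
$$
N^{-o(1)}\|\mathbf v|_U\|\le\eta+C\sqrt d\,\|\mathbf v|_{U^c}\|,
$$
so $\|\mathbf v|_{U^c}\|\ge N^{-o(1)}$. Summing over these eigenvectors yields $\sum_{u\notin U}\|G^{(X)}\mathbf 1_u\|^2\ge N^{1-o(1)}\Theta$. Choose $U$ to index the largest columns. It follows that at least $\lfloor LN/d\rfloor$ vertices satisfy
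$$
\|G^{(X)}\mathbf 1_u\|^2\ge N^{-\varepsilon}\Theta. \tag{6.3}
$$

*Step 2: attaching $X$.* The vectors $\mathbf h_y=(H\mathbf 1_y)|_{X^c}$, $y\in X$, are independent. For $B\ge0$ they satisfy
$$
\mathbb E\langle\mathbf h_y,B\mathbf h_y\rangle\le(1+d)N^{-1}\operatorname{Tr}B. \tag{6.4}
$$
Call $y$ *heavy* if $\langle\mathbf h_y,|G^{(X)}|\mathbf h_y\rangle>N^{2\varepsilon}$. By (6.4), this has probability at most $N^{-\varepsilon}$. So for a constant $r=r(\nu)$, there are at most $r$ heavy vertices with probability $1-N^{-\nu}$.

Put $\mathbf g_y=G^{(X)}\mathbf h_y$, and examine $y=1,\dots,p$ in turn. Let $V$ be the span of the vectors $\mathbf g_{y'}$ accepted so far. *Accept* $y$ if it is not heavy and
$$
\|\mathbf g_y\|^2\ge N^{-2\varepsilon}\Theta,\qquad \|\Pi_V\mathbf g_y\|^2\le N^{-3\varepsilon}\Theta.
$$
The second inequality fails with probability $o(1)$, by (6.2) and (6.4).

For the first inequality, couple the neighbours of $y$ to independent samples $u_i$. With probability at least $1-e^{-L}-o(1)$, some $u_i$ satisfies (6.3). By (6.2), with probability $1-o(1)$, each $G^{(X)}\mathbf 1_{u_i}$ has a projection of squared norm at most $N^{-2\varepsilon}\Theta$ onto the span of the others. Together these give $\|\mathbf g_y\|^2\ge N^{-\varepsilon}\Theta/(2d)$.

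Each $y$ is thus rejected with conditional probability at most $2e^{-L}$. The probability that fewer than $r+1$ vertices are accepted is at most $2^p(2e^{-L})^{p/2}$. This is below $N^{-\nu}$ for large $L$.

*Step 3: a large column in $X$.* Let $\Sigma_{yy'}=\langle\mathbf h_y,G^{(X)}\mathbf h_{y'}\rangle$. By counting dimensions, there is a unit vector $\boldsymbol\phi\in\mathbb C^X$, supported on $r+1$ accepted vertices, such that $\Sigma\boldsymbol\phi$ vanishes on the heavy vertices. Between non-heavy vertices, $|\Sigma_{yy'}|\le N^{2\varepsilon}$ by Cauchy–Schwarz. So $\boldsymbol\psi=(z-H_{XX}-\Sigma)\boldsymbol\phi$ has norm at most $N^{2\varepsilon+o(1)}$.

Schur's formula gives $G\boldsymbol\psi=\boldsymbol\phi+\sum_y\phi_y\mathbf g_y$. The accepted vectors are almost orthogonal, so $\|G\boldsymbol\psi\|^2\ge N^{-2\varepsilon}\Theta/2$. Hence some $y\in X$ has $\|G\mathbf 1_y\|^2\ge N^{-6\varepsilon-o(1)}\Theta$. Thus $X\not\subset Z$. ∎

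**Proposition 6.2.** *With very high probability, the following holds for all parameters as in (6.1). If $\mathcal N(\lambda,\eta)\ge n$ and $\|G(z)\|_1\le N\log^2N$, then*
$$
P_{xx}\le\frac{N^{1+8\varepsilon}\eta^2}{n}\qquad\text{for all }x\text{ with }D_x\ge d/2.
$$

*Proof.* First fix $x$ and the parameters, and write $\tilde G=G^{(\{x\})}(z)$. Condition on $\tilde{\mathbb G}$ and on $D_x=k\in[d/2,Kd]$. By interlacing, we may assume that the conclusion of Lemma 6.1 holds for $\tilde G$, with $\beta$ to be chosen below. Put $s^2=N^{-7\varepsilon}\Theta/4$. We claim that independent uniform samples satisfy
$$
\mathbb P\Big(\Big\|\sum_{i\le k}\tilde G\mathbf 1_{u_i}\Big\|<\frac s2\Big)\le N^{-\nu}. \tag{6.5}
$$

To generate $u_i$, draw $Q$ independent candidates $u_{i,1},\dots,u_{i,Q}$ and then select one of them uniformly. Call $i$ *fresh* if each $\tilde G\mathbf 1_{u_{i,l}}$ is at distance at least $s$ from the span of the vectors of all lexicographically earlier candidates. By Lemma 6.1 and (6.2), each $i$ fails to be fresh with conditional probability at most $2Q\beta$.

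Fix the candidates and the selections at the non-fresh indices. Two different selections at the fresh indices give sums at distance at least $s$, as one sees from the last index where they differ. So at most one selection gives a sum of norm less than $s/2$. The probability in (6.5) is therefore at most
$$
2^k(2Q\beta)^{k/2}+Q^{-k/2}.
$$
Since $k\asymp\log N$, taking $Q$ large and then $\beta$ small proves (6.5).

The neighbours of $x$ are such samples conditioned to be distinct. Hence $\|\tilde GH\mathbf 1_x\|^2\ge s^2/(4d)$ with very high probability. For a unit vector $\mathbf v$ in the range of $P$, put $\mathbf r=(z-H)\mathbf v$, so that $\|\mathbf r\|\le2\eta$. Then
$$
v_x\,\tilde GH\mathbf 1_x=\mathbf v|_{\{x\}^c}-\tilde G(\mathbf r|_{\{x\}^c}),
$$
and the right-hand side has norm at most $3$. Maximizing over $\mathbf v$ gives $P_{xx}\le CdN^{7\varepsilon}/\Theta$.

Finally, take a union bound over $x$, over integer $n$, and over $(\lambda,\eta)$ in a grid of mesh $N^{-2}$. Every window is contained in a grid window of at most twice its length, and passing to it changes $\|G\|_1$ by a bounded factor. ∎

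### 6.2. The upper bound

We first verify the hypothesis on the trace norm. Let $\kappa_0=(E-2)/2$, $\tau=\min(\kappa_0/4,1/2)$ and $U=\{x:D_x>(1+\tau)d\}$. Then $|U|\le N^{1-c_0}$, with $c_0$ independent of $\varepsilon$.

Let $\mathbf w$ be a unit eigenvector with eigenvalue in $[2+\kappa_0,E_1+\kappa_0]$. Testing the eigenvalue equation against $\mathbf e=N^{-1/2}(1,\dots,1)$ gives $\langle\mathbf e,\mathbf w\rangle=O(d^{-1/2})$. Thus $\langle\mathbf w,(\mathbb EH)\mathbf w\rangle=o(1)$, and Lemma 2.1(4) yields $\|\mathbf w|_U\|^2\ge c$. Hence, for $\lambda\in I$ and $\eta\le\kappa_0$,
$$
\mathcal N(\lambda,\eta)\le C\sum_{x\in U}P_{xx}\le CN^{1-c_0}. \tag{6.6}
$$

We claim that, if $8\varepsilon<c_0$,
$$
\mathcal N(\lambda,\eta)\le N\eta\qquad\text{for }\lambda\in I,\quad N^{-1+10\varepsilon}\le\eta\le\kappa_0. \tag{6.7}
$$
Otherwise, choose a violating $\eta$ such that no violation occurs in $[2\eta,\kappa_0]$ at the same $\lambda$. By (6.6), $\eta\le N^{-\varepsilon}$. A dyadic decomposition gives $\|G(\lambda+i\eta)\|_1\le CN\log N$. With $n=\mathcal N(\lambda,\eta)$, Proposition 6.2 and (6.6) give $n^2\le CN^{2-c_0+8\varepsilon}\eta^2$. This contradicts $n>N\eta$, and proves (6.7).

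Now take $\eta=N^{-\rho+11\varepsilon}$ and $n=N^{10\varepsilon}$. By (6.7), the trace norm hypothesis holds for every $\lambda\in I$. Dividing $I$ into intervals of length $\eta$ shows that at most $Cn/\eta=CN^{\rho-\varepsilon}$ eigenvalues $\lambda_j\in I$ have $\mathcal N(\lambda_j,\eta)<n$. For all others, Proposition 6.2 gives
$$
w_j(x)^2\le N^{1-2\rho+20\varepsilon}\qquad\text{whenever }D_x\ge d/2.
$$
On $\mathcal L=\{x:D_x<d/2\}$, the eigenvalue equation and Lemma 2.1(2) give
$$
\lambda_j\max_{\mathcal L}|w_j|\le\frac K{\sqrt d}\max_{\mathcal L}|w_j|+\sqrt d\,\max_{\mathcal L^c}|w_j|.
$$
Thus $\|\mathbf w_j\|_\infty^2\le N^{1-2\rho+21\varepsilon}$. Together with (1.3), this proves the upper bound.

### 6.3. The lower bound

We use the hubs of Section 3, where now $\mu>1/2$. Set
$$
\eta=N^{\mu-1+3\varepsilon},\qquad \eta_1=N^{3\varepsilon}\eta,\qquad s=N^{1-2\mu-9\varepsilon},\qquad Y_x=\sum_{j:\lambda_j\in I}w_j(x)^2\wedge s.
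$$
Note that $Y_x\le1$ and $\eta_1\ge\delta$.

For $\lambda_j\in I$ we have $\mathbf w_j|_{\mathcal V^c}=R(\lambda_j)\big(H(\mathbf w_j|_{\mathcal V})\big)|_{\mathcal V^c}$. By Lemma 3.1 and (2.2), it follows that $\|\mathbf w_j|_{\mathcal V}\|\ge c$. So at most $C\sum_{x\in\mathcal V}Y_x$ of these eigenvectors have $\|\mathbf w_j\|_\infty^2\le s$. We shall prove
$$
\mathbb E[Y_x\mid D_x=k]\le N^{-3\varepsilon+o(1)}\qquad\text{for }k_0\le k\le Kd. \tag{6.8}
$$
By Markov's inequality, with high probability there are then at most $N^{\rho-\varepsilon}$ such eigenvectors. Since $s\ge N^{1-2\rho-11\varepsilon}$, the lower bound follows.

To prove (6.8), condition on $\tilde{\mathbb G}$, where we may assume that $\tilde H_0$ is regular. Couple the neighbours of $x$ to independent samples, and define $\mathbf h$ and $a(\lambda)$ from $\tilde H_0$ as in Section 3.3. Let $\lambda$ range over a grid of mesh $\eta$ in $I$, and put $z=\lambda+i\eta$. Set
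$$
B(z)=(z-\tilde H)^{-1}-(z-\tilde H_0)^{-1},\qquad \gamma(z)=\frac1d\sum_{i,l}|B(z)_{u_iu_l}|.
$$

The matrix $B(z)$ has rank at most $2|\tilde{\mathcal V}|$. By interlacing, $\tilde H$ has at most $2|\tilde{\mathcal V}|$ eigenvalues within $\kappa/2$ of $I$. The trace norm of $B(z)$ is at most the sum of the $2|\tilde{\mathcal V}|$ largest singular values of each of the two resolvents. Summing over the grid gives
$$
\sum_\lambda\|B(z)\|_1\le C|\tilde{\mathcal V}|\,\eta^{-1}\log N. \tag{6.9}
$$
Moreover, $\mathbb E|B(z)_{u_iu_l}|\le\|B(z)\|_1/N$, both for $i=l$ and for $i\ne l$.

Schur's formula gives $1/G_{xx}(z)=a(\lambda)+O(\eta+\gamma(z))$, and $a(\lambda)$ is real. At a grid point with $|a(\lambda)|\ge\eta_1$, we therefore have
$$
\sum_{j:|\lambda_j-\lambda|\le\eta}w_j(x)^2\le1\wedge2\eta|\operatorname{Im}G_{xx}(z)|\le\frac{C\eta^2}{a(\lambda)^2}+\frac{C\gamma(z)}{|a(\lambda)|}.
$$
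Apply Lemma 3.4, conditioning on $u_i$ and $u_l$ in each term of $\gamma$, and then use (6.9). The expected contribution of these grid points to $Y_x$ is at most
$$
N^{o(1)}\Big(\frac\eta{\eta_1}+\frac{|\tilde{\mathcal V}|}{N\eta}\Big).
$$

A grid point has $|a(\lambda)|<\eta_1$ with probability at most $Cd\eta_1$. Its window then contributes at most $s$ for each eigenvalue of $H$ that it contains. By interlacing, it contains at most one more eigenvalue of $H$ than of $\tilde H$. The expected contribution of these grid points is thus at most
$$
Cd\,\eta_1s\,(|\tilde{\mathcal V}|+1/\eta).
$$
Finally, $\mathbb E|\tilde{\mathcal V}|\le N^{\mu+o(1)}$ and $1/\eta\le N^\mu$. After averaging over $\tilde{\mathbb G}$, both contributions are at most $N^{-3\varepsilon+o(1)}$. This proves (6.8), and with it Theorem 1.3. ∎
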